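\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\supp}{supp}

\title{The Ramsey number of books with long spines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The book $B_n^{(k)}$ is the join of a $K_k$, its spine, with an independent set of $n$ pages. We prove that
\[r(B_n^{(s)},B_n^{(k)})\le (Ck/s)^s\, n/(\log (k/s))^{s-1}\]
for all $n$ and all $k\ge 3s$, where $C$ is an absolute constant. As soon as $n\ge 10k^2$, a random colouring matches this bound up to the value of $C$ and a single logarithmic factor. The case $n=1$ extends the logarithmic saving of Ajtai, Koml\'os and Szemer\'edi for complete graphs to the entire off-diagonal range. In particular, it improves the Erd\H{o}s--Szekeres bound by a factor superexponential in $s$ whenever $2\le s=o(k)$.
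\end{abstract}

\section{Introduction}

Given graphs $H_1$ and $H_2$, the Ramsey number $r(H_1,H_2)$ is the least $N$ for which every red/blue-colouring of the edges of $K_N$ contains a red $H_1$ or a blue $H_2$. The basic estimate for complete graphs, due to Erd\H{o}s and Szekeres~\cite{ES}, is
\begin{equation}\label{eq:ES}
r(K_{s+1},K_{k+1})\le\binom{k+s}{s}.
\end{equation}
For fixed $s$, Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} improved this by a factor of order $(\log k)^{s-1}$, but their gain disappears once $s$ reaches $\log k$. For larger $s\le k$, the work of Campos, Griffiths, Morris and Sahasrabudhe~\cite{CGMS} and of Gupta, Ndiaye, Norin and Wei~\cite{GNNW} saves a factor exponential in $s$, with a bounded base. We refer to Morris~\cite{M} for an account of both regimes.

Our approach to \eqref{eq:ES} is through books. The book $B_n^{(k)}$ is formed from a copy of $K_k$, the spine, and $n$ further vertices, the pages, each joined to the whole spine. Thus $B_1^{(k)}=K_{k+1}$. Erd\H{o}s, Faudree, Rousseau and Schelp~\cite{EFRS} asked whether random colourings are asymptotically optimal for books, and Thomason~\cite{T} conjectured a bound of this strength for every $n$, including $n=1$. Conlon~\cite{C} proved that $r(B_n^{(k)},B_n^{(k)})=2^kn+o_k(n)$. Conlon, Fox and Wigderson~\cite{CFW1,CFW2} then improved the error term and studied books with different numbers of pages.

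In these theorems the spine is fixed and $n$ is enormous, so they say nothing about complete graphs. As Conlon pointed out, one would like an estimate that survives when the spine is long. Our main result gives such an estimate for books with unequal spines, with no relation at all between $n$ and the other parameters. All logarithms are natural.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that, for all natural numbers $n$, $s$ and $k$ with $k\ge 3s$,
\[r(B_n^{(s)},B_n^{(k)})\le\left(\frac{Ck}{s\log(k/s)}\right)^s n\log(k/s).\]
Moreover, if $n\ge 10k^2$, then
\[r(B_n^{(s)},B_n^{(k)})\ge\frac16\left(\frac{k}{s\log(k/s)}\right)^s n.\]
\end{theorem}

The lower bound comes from a random colouring, and the content of the theorem is the upper bound. The last factor of $\log(k/s)$ is needed when $s=1$, as is shown by $k$ red copies of $K_n$ joined in blue. It can be absorbed into $C$ when $s\ge\log\log k$. Hence, throughout the range $\log\log k\le s\le k/3$ and $n\ge 10k^2$,
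\[\left(r(B_n^{(s)},B_n^{(k)})/n\right)^{1/s}=\Theta\left(\frac{k}{s\log(k/s)}\right).\]
Because the upper bound is uniform in $n$, it also applies to complete graphs. Since $(k/s)^s\le\binom{k+s}{s}$, we have the following.

\begin{corollary}\label{cor:cliques}
For all $k\ge 3s$,
\[r(K_{s+1},K_{k+1})\le\frac{C^s}{(\log(k/s))^{s-1}}\binom{k+s}{s}.\]
\end{corollary}

The base of the exponential saving over \eqref{eq:ES} therefore tends to infinity with $k/s$, however large $s$ is. For large fixed $s$, the corollary also replaces the constant $1+o(1)$ in the bound $(1+o(1))k^s/(\log k)^{s-1}$ of Li, Rousseau and Zang~\cite{LRZ} by $(C/s)^s+o(1)$. There is limited room for improvement. Brada\v{c}~\cite{B} showed that $r(K_{s+1},K_{k+1})\ge (k/s)^{(1-o(1))s}$ as $s$ and $k/s$ tend to infinity and, for fixed $s\ge4$, the exponent of the logarithm is now known to be correct~\cite{O}.

Theorem~\ref{thm:main} rests on a result about independent sets. For vertex sets $S$ and $T$ in a graph, not necessarily disjoint, let $d(S,T)$ be the proportion of pairs in $S\times T$ that are edges. Call a graph on $N$ vertices \emph{$(h,\delta)$-sparse} if $N\ge e^h$ and $d(S,T)\le\delta$ whenever $|S|,|T|\ge e^{-h}N$.

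\begin{theorem}\label{thm:ind}
There is a constant $c>0$ such that the following holds for $0<p\le c$ and $h\ge c^{-1}\log(1/p)$. Every $(h,p^{0.95})$-sparse graph with $N$ vertices and average degree at most $pN$ contains an independent set $I$ with $|I|\ge ch/p$ such that at least $e^{-h}N$ vertices outside $I$ have no neighbour in $I$.
\end{theorem}

A greedy algorithm would find such a set if the density among the available vertices stayed at $O(p)$. The hypothesis only keeps this density below $p^{0.95}$, which is far too weak. We therefore run the algorithm with weights on the vertices, chosen afresh at each step to minimise a combination of entropy and density. The cost of a step is then governed by the excess codegree of a typical edge, and the heart of the proof is Lemma~\ref{lem:key}, which shows that many edges of large excess codegree force a large dense pair.

Several of the ideas have precedents. Following the density along a random greedy algorithm goes back to~\cite{AKS}, and balancing the sizes of sets against their density is central to~\cite{CGMS,GNNW}. Our sparseness condition is a weak form of the spreadness used by Kelley and Meka~\cite{KM}, and the last step of Lemma~\ref{lem:key} is a form of their sifting. Finding homogeneous submatrices through the trace norm or a factorisation norm appears in~\cite{ST,BHT}. The link between third moments and the response of a covariance matrix to small tilts is familiar from Eldan's stochastic localisation~\cite{E}.

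\section{Preliminaries}

We first record two facts about colourings without books. The rest of the section leads to the proof of Theorem~\ref{thm:ind}.

\subsection{Colourings without books}

Given $s$ and $k\ge3s$, write $q=s/k$ and $\Lambda=\log(1/q)$. By $B_n^{(0)}$ we mean a set of $n$ vertices. The first lemma is the Erd\H{o}s--Szekeres argument with counting.

\begin{lemma}\label{lem:chase}
Let $0\le j\le s$ and let $X$ be a set of at least $ne^{3s}q^{-j}$ vertices in a red/blue-coloured complete graph. If $X$ contains no blue $B_n^{(k)}$, then it contains a red $B_n^{(j)}$ and at least $(e^{-3s}q^j|X|)^j$ ordered $j$-tuples spanning red cliques.
\end{lemma}

\begin{proof}
Start with $U=X$. If some vertex of $U$ has at least $(1-q)|U|$ blue neighbours in $U$, take the first such vertex and replace $U$ by these neighbours. Otherwise, take any vertex of $U$ and replace $U$ by its red neighbourhood in $U$. Stop after $j$ red steps or $k$ blue steps.

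After $i$ red and $i'$ blue steps we have $|U|\ge(q/2)^i(1-q)^{i'}|X|$. Indeed, since $(1-q)^k\ge e^{-2s}$, this bound is at least $2/q$ when $i<j$, so a red step retains more than $q|U|-1\ge q|U|/2$ vertices. In particular, $|U|\ge e^{-3s}q^j|X|\ge n$ throughout. As there is no blue $B_n^{(k)}$, the process ends with $j$ red steps, which give a red $B_n^{(j)}$. There were at least $e^{-3s}q^j|X|$ choices at each red step, which gives the count.
\end{proof}

The second is an application of dependent random choice (see~\cite{FS}).

\begin{lemma}\label{lem:drc}
Suppose that $s\ge200$ and $\Lambda\ge10^5$. In a colouring with no red $B_n^{(s)}$ and no blue $B_n^{(k)}$, any two sets $S$ and $T$ of order at least $nq^{-0.9999s}$ have red density less than $q^{0.95}$.
\end{lemma}

\begin{proof}
Suppose that the density is at least $\delta=q^{0.95}$. Let
\[j=\lceil s/200\rceil\le s/100,\qquad t=100j,\qquad\gamma=e^{-3s}q^j,\qquad\theta=\tfrac12\delta^j\gamma^{1/100}.\]
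Call a tuple in $S^j$ bad if it has fewer than $\theta|T|$ common red neighbours in $T$. Choose $t$ vertices of $T$ uniformly and independently, let $X$ be their common red neighbourhood in $S$ and let $Y$ count the bad tuples in $X^j$. By convexity, $\E|X|^j\ge(\delta^t|S|)^j$, while $\E Y\le\theta^t|S|^j\le\frac12\gamma^j(\delta^t|S|)^j$. There is therefore an outcome with
\[|X|^j-Y/\gamma^j\ge\tfrac12(\delta^t|S|)^j.\]
For this outcome, $Y<(\gamma|X|)^j$ and $|X|\ge\frac12q^{0.95s}|S|\ge ne^{3s}q^{-j}$. By Lemma~\ref{lem:chase}, some red $K_j$ in $X$ is not bad. Since $0.04j\ge s/5000$, the number of its common red neighbours is at least
\[\theta|T|=\tfrac12e^{-0.03s}q^{0.96j}|T|\ge\tfrac12e^{-0.03s}q^{-s/10000}\cdot nq^{-(s-j)}\ge ne^{3s}q^{-(s-j)}.\]
By Lemma~\ref{lem:chase} again, these neighbours contain a red $B_n^{(s-j)}$. Together with the $K_j$, this forms a red $B_n^{(s)}$, a contradiction.
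\end{proof}

\subsection{Measures on sparse graphs}

For the remainder of this section, $p$ is smaller than a suitable absolute constant, $h\ge20000\log(1/p)$ and
\[\delta=p^{0.95},\qquad a=h/1000,\qquad\beta=a/p.\]
We fix an $(h,\delta)$-sparse graph $G$ with vertex set $V$, $|V|=N$, and adjacency matrix $A$.

Measures are identified with vectors, so $A\nu(x)$ is the $\nu$-measure of the neighbourhood $N_G(x)$. We write $\nu(f)$ for the integral of a function $f$ and $\|f\|_\nu$ for its $L^2(\nu)$-norm. A measure on $V$ is \emph{flat} if its total mass is at most $1$ and each vertex has mass at most $e^h/(2N)$.

\begin{lemma}\label{lem:flat}
If $\mu$ and $\nu$ are flat, then $\langle\mu,A\nu\rangle\le\delta$. Moreover, fewer than $2e^{-h}N$ vertices $x$ have $A\nu(x)>\delta$.
\end{lemma}

\begin{proof}
Let $m=\lceil e^{-h}N\rceil\le2e^{-h}N$. A flat measure gives each vertex mass at most $1/m$, so it is dominated by a convex combination of uniform measures on sets of order $m$. This proves the first claim. If the second failed, the uniform measure on the exceptional vertices would be flat and would contradict the first.
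\end{proof}

For probability measures, let $D(\pi\|\rho)=\sum\pi\log(\pi/\rho)\ge0$ be the relative entropy, and write $D(\pi)$ when $\rho$ is uniform on $V$ or $V^2$. We use two standard properties. First, if $\pi$ has marginals $\mu$ and $\mu'$, then
\begin{equation}\label{eq:chain}
D(\pi\|\alpha\times\alpha')=D(\pi\|\mu\times\mu')+D(\mu\|\alpha)+D(\mu'\|\alpha').
\end{equation}
Second, for any event $F$,
\begin{equation}\label{eq:event}
D(\pi\|\rho)\ge\pi(F)\log(1/\rho(F))-\log2,
\end{equation}
and the term $\log2$ may be omitted if $\pi(F)=1$.

We also need Cheeger's inequality for Markov chains~\cite{SJ}. It says that if a finite reversible chain, started in its stationary distribution conditioned on any set of measure at most $1/2$, leaves that set in one step with probability at least $\varphi$, then its second largest eigenvalue is at most $1-\varphi^2/2$.

\subsection{A lemma on codegrees}

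In the application of the next lemma, $P_y$ and $Q_z$ will be centred indicators that a random vertex is adjacent to $y$ and to $z$, so that $K(y,z)$ measures the excess codegree of $y$ and $z$. Set $C_0=10^9$.

\begin{lemma}\label{lem:key}
Suppose that $a\ge p^{-1/3}$. Let $P_y$ and $Q_z$, for $y,z\in V$, be random variables on a finite probability space, each with mean zero, variance at most $11p$ and values in $[-3\delta,2]$. Define
\[K(y,z)=\beta\,\E[P_yQ_z],\qquad E=\{(y,z):A(y,z)=1,\ K(y,z)\ge C_0\}.\]
If $\nu$ and $\nu'$ are probability measures giving each vertex mass at most $e^{3a}/N$ and $(\nu\times\nu')(K^2)\le p^{0.8}$, then $(\nu\times\nu')(E)<p^{1.25}$.
\end{lemma}

Passing to a random neighbourhood favours pairs of large codegree, so repeating this ought to make $E$ dense. The danger is that rare non-edges of still larger codegree take over. We exclude this by also minimising the trace norm of $K$, which turns out to control its third moment.

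\begin{proof}
Suppose that $(\nu\times\nu')(E)\ge p^{1.25}$, and let $b=300a/\log(1/p)\ge4$. For a probability measure $\pi$ on $E$ with marginals $\mu$ and $\mu'$, let $\tau(\pi)$ be twice the trace norm, that is, twice the sum of the singular values, of the matrix $(\sqrt{\mu(y)}\,K(y,z)\sqrt{\mu'(z)})$. If $u_y$ and $w_z$ are vectors with $K(y,z)=\langle u_y,w_z\rangle$ on $\supp\mu\times\supp\mu'$, then
\begin{equation}\label{eq:trace}
\tau(\pi)\le\pi(|u_y|^2+|w_z|^2).
\end{equation}
For probability measures $\alpha$ and $\alpha'$ on $V$, let $v(\alpha,\alpha')=(\alpha\times\alpha')(K^2)$ and
\[\Psi(\pi,\alpha,\alpha')=D(\pi)+\tau(\pi)+2b\,D(\pi\|\alpha\times\alpha')+b\log v(\alpha,\alpha'),\]
with $\Psi=\infty$ if the third term is infinite. Since $K\ge1$ on $E$, \eqref{eq:event} gives $D(\pi\|\alpha\times\alpha')\ge-\log v$, so $\Psi\ge-b\log v$. The sublevel sets of $\Psi$ therefore stay away from $v=0$ and, by lower semicontinuity, $\Psi$ attains its minimum. From now on, $(\pi,\alpha,\alpha')$ is a minimiser, $\mu$ and $\mu'$ are the marginals of $\pi$ and $v=v(\alpha,\alpha')$.

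\medskip\noindent\emph{The second moment.} We first show that $v\le1$. Let $\pi_0$ be $\nu\times\nu'$ conditioned on $E$. Then $D(\pi_0)\le6a+1.25\log(1/p)\le7a$. Taking $u_y=\sqrt\beta P_y$ and $w_z=\sqrt\beta Q_z$ in \eqref{eq:trace} gives $\tau(\pi_0)\le22a$. Hence
\begin{equation}\label{eq:upper}
\Psi(\pi,\alpha,\alpha')\le\Psi(\pi_0,\nu,\nu')\le29a+(2.5-0.8)b\log(1/p)\le1.8\,b\log(1/p).
\end{equation}
For a lower bound, let $S=\{y:\mu(y)\le e^h/(2N)\}$ and define $S'$ from $\mu'$ in the same way. As $x\log x\ge-1/e$, we have $D(\mu)\ge(h-1)\mu(V\setminus S)-1/e$, and similarly for $\mu'$. By \eqref{eq:chain}, $D(\mu)+D(\mu')\le D(\pi)$, so the event $F=E\cap(S\times S')$ satisfies
\[\pi(F)\ge1-\frac{D(\pi)+1}{h-1}.\]
On the other hand, $(\mu\times\mu')(F)\le\delta$ by Lemma~\ref{lem:flat}. Using \eqref{eq:chain}, \eqref{eq:event} and $2b\log(1/\delta)=570a\le h-1$, we obtain
\[D(\pi)+2b\,D(\pi\|\alpha\times\alpha')\ge1.9\,b\log(1/p)-2b\log2-1.\]
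Comparison with \eqref{eq:upper} shows that $v\le1$.

\medskip\noindent\emph{Perturbing the minimiser.} On $\supp\mu\times\supp\mu'$, write $K(y,z)=\sum_i\sigma_i\chi_i(y)\chi_i'(z)$, where $\sigma_1\ge\sigma_2\ge\dots>0$ and the families $(\chi_i)$ and $(\chi_i')$ are orthonormal in $L^2(\mu)$ and $L^2(\mu')$. Let $u_y=(\sqrt{\sigma_i}\chi_i(y))_i$ and $w_z=(\sqrt{\sigma_i}\chi'_i(z))_i$. These vectors give equality in \eqref{eq:trace}. For a probability measure $\tilde\pi$ on $\supp\pi$, set
\[\Delta(\tilde\pi)=\tilde\pi(|u_y|^2+|w_z|^2)-\tau(\tilde\pi)\ge0,\]
so that $\Delta(\pi)=0$. On $\supp\pi$, define
\[\ell(y,z)=\log(N^2\pi(y,z))+|u_y|^2+|w_z|^2+2b\log\frac{\pi(y,z)}{\alpha(y)\alpha'(z)}.\]
Then $\Psi(\tilde\pi,\alpha,\alpha')\le\tilde\pi(\ell)+(1+2b)D(\tilde\pi\|\pi)+b\log v$, with equality at $\tilde\pi=\pi$. Since $D(\tilde\pi\|\pi)$ is of second order in $\tilde\pi-\pi$, minimality forces $\ell$ to be constant on $\supp\pi$.

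Consider the probability measures $\rho_0=\alpha\times\alpha'$ and $\rho_1=K^2\rho_0/v$. Given $f,g:V\to[0,\infty)$, write $fg$ for the function $f(y)g(z)$. If $\pi(fg)>0$, let $\tilde\pi$, $\tilde\alpha$ and $\tilde\alpha'$ be the probability measures proportional to $fg\pi$, $f\alpha$ and $g\alpha'$. Then
\[\frac{\tilde\pi}{\tilde\alpha\times\tilde\alpha'}=\frac{\pi}{\alpha\times\alpha'}\cdot\frac{\rho_0(fg)}{\pi(fg)}\ \text{ on }\supp\tilde\pi,\qquad v(\tilde\alpha,\tilde\alpha')=v\cdot\frac{\rho_1(fg)}{\rho_0(fg)}.\]
As $\ell$ is constant, the inequality $\Psi(\tilde\pi,\tilde\alpha,\tilde\alpha')\ge\Psi(\pi,\alpha,\alpha')$ becomes
\begin{equation}\label{eq:master}
\Delta(\tilde\pi)\le D(\tilde\pi\|\pi)+b\log\frac{\rho_0(fg)\rho_1(fg)}{\pi(fg)^2}.
\end{equation}
The rest of the proof consists of choosing $f$ and $g$.

Let $\mu_1$ and $\mu_1'$ be the marginals of $\rho_1$. Taking $f=1+t\xi$ and $g=1$, with $\xi$ arbitrary and $t$ small of either sign, the first-order term on the right of \eqref{eq:master} must vanish. The same applies with the two sides exchanged, so
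\begin{equation}\label{eq:marg}
\alpha+\mu_1=2\mu,\qquad\alpha'+\mu_1'=2\mu'.
\end{equation}
In particular, $\alpha\le2\mu$. As $D(\pi\|\rho_0)$ is finite, $\alpha$ and $\mu$ have the same support, as do $\alpha'$ and $\mu'$. Next, if $f$ and $g$ take values in $[0,1]$, then $D(\tilde\pi\|\pi)\le\log(1/\pi(fg))$, so
\begin{equation}\label{eq:rect}
\pi(fg)^{2+1/b}\le\rho_0(fg)\rho_1(fg).
\end{equation}
This also holds trivially when $\pi(fg)=0$.

\medskip\noindent\emph{Regularity and expansion.} Apply \eqref{eq:rect} with $g=1$ and $f$ the indicator of $S=\{y:\mu(y)\ge R\alpha(y)\}$. Since $\mu_1\le2\mu$, we get $\mu(S)\le(2/R)^b$. As $b\ge4$, integration over $R$ gives $\|\mu/\alpha\|_\mu^2\le8$, so $\|\mu/\alpha\|_{\mu_1}^2\le16$. The same holds on the other side. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:vprime}
v':=\sum_i\sigma_i^2=(\mu\times\mu')(K^2)=v\,\rho_1\!\left(\frac{\mu}{\alpha}\cdot\frac{\mu'}{\alpha'}\right)\le16v\le16.
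\end{equation}

Now consider the random walk on the disjoint union of $\supp\mu$ and $\supp\mu'$ with edge weights $\pi(y,z)$. It is reversible, with stationary distribution $(\mu+\mu')/2$. Take subsets $S$ and $T$ of the two sides with $0<t=(\mu(S)+\mu'(T))/2\le1/2$, and let $x=(\alpha(S)+\alpha'(T))/2$. Then $\rho_0(S\times T)\le x^2$ and, by \eqref{eq:marg},
\[\rho_1(S\times T)\le\tfrac12(\mu_1(S)+\mu_1'(T))=2t-x.\]
Since $x^2(2t-x)\le\frac{32}{27}t^3$, \eqref{eq:rect} gives
\[\left(\frac{\pi(S\times T)}{t}\right)^{2+1/b}\le\frac{32}{27}\,t^{1-1/b}\le\frac{32}{27}\,2^{-3/4}<0.71,\]
and so $\pi(S\times T)\le0.9t$. The walk therefore leaves $S\cup T$ with probability $1-\pi(S\times T)/t\ge0.1$. By Cheeger's inequality, its second eigenvalue is at most $1-1/200$.

\medskip\noindent\emph{The third moment.} Let $\Gamma$ be a real symmetric matrix and put
\[\phi(y)=\langle u_y,\Gamma u_y\rangle,\qquad\psi(z)=\langle w_z,\Gamma w_z\rangle,\qquad\|\Gamma\|_\sigma^2=\sum_{i,j}\sigma_j\Gamma_{ij}^2.\]
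Note that $\mu(\phi)=\mu'(\psi)=\sum_i\sigma_i\Gamma_{ii}$ and $\mu(|\Gamma u_y|^2)=\mu'(|\Gamma w_z|^2)=\|\Gamma\|_\sigma^2$. We claim that
\begin{equation}\label{eq:var}
\|\phi-\mu(\phi)\|_\mu\le400\|\Gamma\|_\sigma.
\end{equation}
Let $\xi(y)$ be the conditional expectation of $\phi(y)-\psi(z)$ given $y$ under $\pi$, so that $\mu(\xi)=0$. Apply \eqref{eq:master} with $f=1-t\xi$ and $g=1$. Here $\pi(f)=1$ and, by \eqref{eq:marg}, $\rho_0(f)+\rho_1(f)=2$, so the last term is at most zero. Hence
\[\Delta(\tilde\pi)\le D(\tilde\pi\|\pi)=\tfrac12t^2\|\xi\|_\mu^2+O(t^3).\]
On the other hand, we may use the vectors $e^{t\Gamma/2}u_y$ and $e^{-t\Gamma/2}w_z$ in \eqref{eq:trace}. Since $\tilde\pi(\phi-\psi)=-t\|\xi\|_\mu^2$, expanding the exponentials gives
\[\Delta(\tilde\pi)\ge t^2\|\xi\|_\mu^2-t^2\|\Gamma\|_\sigma^2+O(t^3).\]
Thus $\|\xi\|_\mu^2\le2\|\Gamma\|_\sigma^2$. By symmetry, the same bound holds for the conditional expectation $\xi'(z)$ of $\psi(z)-\phi(y)$ given $z$. If $\mathcal P$ is the transition operator of the walk above, then $1-\mathcal P$ maps the mean-zero function $(\phi-\mu(\phi),\psi-\mu'(\psi))$ to $(\xi,\xi')$. The spectral gap now gives
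\[\|\phi-\mu(\phi)\|_\mu^2\le200^2(\|\xi\|_\mu^2+\|\xi'\|_{\mu'}^2)\le400^2\|\Gamma\|_\sigma^2,\]
proving \eqref{eq:var}.

Let $X_{ijl}=\alpha(\chi_i\chi_j\chi_l)$ and $X'_{ijl}=\alpha'(\chi'_i\chi'_j\chi'_l)$, so that
\begin{equation}\label{eq:cube}
\rho_0(K^3)=\sum_{i,j,l}\sigma_i\sigma_j\sigma_lX_{ijl}X'_{ijl}.
\end{equation}
Fix $l$ and let $Y_l=\sum_{i,j\ge l}\sigma_i\sigma_jX_{ijl}^2$. Take $\Gamma_{ij}=\sqrt{\sigma_i\sigma_j}X_{ijl}$ for $i,j\ge l$, with all other entries zero. Then
\[Y_l=\alpha(\phi\chi_l),\qquad\|\Gamma\|_\sigma^2\le\sigma_lY_l,\qquad|\mu(\phi)|\le\sqrt{v'Y_l}.\]
Since $\alpha\le2\mu$, \eqref{eq:var} implies that $Y_l\le800\sqrt{\sigma_lY_l}+\sqrt{v'Y_l}\,|\alpha(\chi_l)|$, and hence
\[Y_l\le2\cdot800^2\sigma_l+2v'\alpha(\chi_l)^2.\]
Bessel's inequality gives $\sum_l\alpha(\chi_l)^2\le\|\alpha/\mu\|_\mu^2\le2$, while $\sigma_1\le4$ by \eqref{eq:vprime}. As $X_{ijl}$ is symmetric in its indices,
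\[\sum_{i,j,l}\sigma_i\sigma_j\sigma_lX_{ijl}^2\le3\sum_l\sigma_lY_l\le4\cdot10^6v'.\]
The same holds for $X'$. By \eqref{eq:cube}, the Cauchy--Schwarz inequality and \eqref{eq:vprime},
\begin{equation}\label{eq:third}
\rho_1(K)=\rho_0(K^3)/v\le10^8.
\end{equation}

\medskip\noindent\emph{Sampling a neighbourhood.} Finally, consider the random functions
\[f(y)=p(1+p^{-2/3}P_y),\qquad g(z)=p(1+p^{-2/3}Q_z).\]
They take values in $[0,1]$ and satisfy $\E[f(y)g(z)]=p^2(1+K(y,z)/\lambda)$, where $\lambda=ap^{1/3}\ge1$. Take square roots in \eqref{eq:rect} and then expectations, using Jensen's inequality on the left and the Cauchy--Schwarz inequality on the right. Since $\pi(K)\ge C_0$, $\rho_0(K)\le\sqrt v\le1$ and $\rho_1(K)\le10^8$, we find that
\[1+C_0/\lambda\le p^{-1/b}(1+10^8/\lambda).\]
But $p^{-1/b}=\exp(\log^2(1/p)/(300a))\le e^{1/\lambda}\le1+2/\lambda$. Therefore, $C_0\le2+3\cdot10^8$, a contradiction.
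\end{proof}

\subsection{Independent sets in sparse graphs}

Let $M=\lceil\delta/p\rceil$, so that $2\le M\le2p^{-0.05}$. For non-empty $U\subseteq V$, define
\[\Phi(U)=\min\left\{\frac1M\sum_{i=1}^MD(\nu_i)+\frac{\beta}{M^2}\sum_{i<j}\langle\nu_i,A\nu_j\rangle\right\},\]
where the minimum is over probability measures $\nu_1,\dots,\nu_M$ supported on $U$. The terms with $i=j$ are deliberately left out. This will let us bound the singular values of $A$ between different measures, while sparseness keeps the omitted terms small.

\begin{lemma}\label{lem:step}
If $\Phi(U)\le a$ and $I$ is a set of at most $a/p$ vertices, then there is $x\in U\setminus I$ with $\Phi(U\setminus N_G(x))\le\Phi(U)+2C_0p$.
\end{lemma}

\begin{proof}
Let $\nu_1,\dots,\nu_M$ attain the minimum and put $d_i=\frac1M\sum_{j\ne i}A\nu_j$. Since $x\log x$ has infinite slope at zero, each $\nu_i$ is positive on all of $U$. By stationarity, there are constants $F_i$ with
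\begin{equation}\label{eq:gibbs}
\log(N\nu_i(y))=F_i-\beta d_i(y)\qquad(y\in U).
\end{equation}
It follows that, at any other probability measures $\tilde\nu_1,\dots,\tilde\nu_M$ on $U$, the quantity being minimised equals
\begin{equation}\label{eq:expand}
\Phi(U)+\frac1M\sum_iD(\tilde\nu_i\|\nu_i)+\frac{\beta}{M^2}\sum_{i<j}\langle\tilde\nu_i-\nu_i,A(\tilde\nu_j-\nu_j)\rangle.
\end{equation}
Write $[\xi,\eta]_{ij}=\langle\xi\nu_i,A(\eta\nu_j)\rangle$. Suppose that $i\ne j$ and $\nu_i(\xi)=\nu_j(\eta)=0$. Perturbing only $\nu_i$ and $\nu_j$, by small multiples of $\xi\nu_i$ and $\eta\nu_j$, and using minimality in \eqref{eq:expand}, we obtain
\begin{equation}\label{eq:op}
|[\xi,\eta]_{ij}|\le\frac M\beta\|\xi\|_{\nu_i}\|\eta\|_{\nu_j}.
\end{equation}

We next bound the atoms. By \eqref{eq:gibbs}, $F_i=D(\nu_i)+\beta\nu_i(d_i)$, so the average of the $F_i$ is at most $2\Phi(U)\le2a$. Choose $j$ with $F_j\le2a$, so that $\nu_j$ is flat. For each $i$, the inequalities $D(\nu_j\|\nu_i)\ge0$ and $d_i\le d_j+\frac1MA\nu_j$, together with Lemma~\ref{lem:flat}, give
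\[F_i\le D(\nu_j)+\beta\nu_j(d_i)\le F_j+\frac\beta M\langle\nu_j,A\nu_j\rangle\le2a+\frac{\beta\delta}M\le3a.\]
Thus every $\nu_i$ gives each vertex mass at most $e^{3a}/N$ and, in particular, is flat.

Let $W$ be the set of $y\in U\setminus I$ such that $A\nu_j(y)\le\delta$ for all $j$ and $\frac1M\sum_jA\nu_j(y)\le5p$. By Lemma~\ref{lem:flat}, the first condition fails for at most $2Me^{-h}N$ vertices. If the first holds and the second fails, then $d_i(y)>4p$ for every $i$, so $\nu_i(y)\le e^{-a}/N$ by \eqref{eq:gibbs}. Since $N\ge e^h$ and $a\ge20\log(1/p)$,
\begin{equation}\label{eq:W}
\nu_i(V\setminus W)\le(2M+a/p)e^{3a-h}+e^{-a}\le p^{10}.
\end{equation}

For $x\in W$, let $\tilde\nu_i$ be $\nu_i$ conditioned on $U\setminus N_G(x)$. Then $\tilde\nu_i=(1+\xi_x^i)\nu_i$, where
\[\xi_x^i(y)=-\frac{A(x,y)-A\nu_i(x)}{1-A\nu_i(x)},\]
and $D(\tilde\nu_i\|\nu_i)=-\log(1-A\nu_i(x))\le2A\nu_i(x)$. By \eqref{eq:expand},
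\begin{equation}\label{eq:cost}
\Phi(U\setminus N_G(x))\le\Phi(U)+10p+\frac\beta{M^2}\sum_{i<j}[\xi_x^i,\xi_x^j]_{ij}.
\end{equation}
Let $\omega_g$ be $\nu_g$ conditioned on $W$, noting that $\omega_g\le2\nu_g$. Choose $g\in\{1,\dots,M\}$ uniformly and then choose $x$ according to $\omega_g$. We will show that, for all $i<j$,
\begin{equation}\label{eq:goal}
\beta\,\E[\xi_x^i,\xi_x^j]_{ij}\le C_0\langle\nu_i,A\nu_j\rangle+2p.
\end{equation}
As $M^{-2}\sum_{i<j}\langle\nu_i,A\nu_j\rangle\le a/\beta=p$, this and \eqref{eq:cost} prove the lemma.

Suppose first that $a<p^{-1/3}$. For $x\in W$, the measures $\delta^{-1}A(x,\cdot)\nu_i$ are flat, and
\[\xi_x^i(y)\xi_x^j(z)\le2(A(x,y)A(x,z)+\delta^2).\]
Lemma~\ref{lem:flat} therefore gives $\beta[\xi_x^i,\xi_x^j]_{ij}\le4\beta\delta^3\le p$, as required.

Suppose now that $a\ge p^{-1/3}$. For $x\in W$ and $y\in V$, define
\[L_{gi}(x,y)=A(x,y)-A\nu_i(x)-A\omega_g(y)+\langle\omega_g,A\nu_i\rangle.\]
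This is $A$ centred in both variables with respect to $\omega_g\times\nu_i$. Viewed as an operator from $L^2(\nu_i)$ to $L^2(\omega_g)$, it has Hilbert--Schmidt norm at most $\langle\omega_g,A\nu_i\rangle^{1/2}\le\sqrt\delta$. If $g\ne i$, then \eqref{eq:op} and $\omega_g\le2\nu_g$ show that its operator norm is at most $2M/\beta$. Let
\[K^*(y,z)=\beta\,\E[L_{gi}(x,y)L_{gj}(x,z)].\]
Each value of $g$ differs from at least one of $i$ and $j$, so
\begin{equation}\label{eq:HS}
(\nu_i\times\nu_j)((K^*)^2)\le4M^2\delta\le p^{0.8}.
\end{equation}

Set $P_y=L_{gi}(x,y)$ and $Q_y=L_{gj}(x,y)$ for $y\in W$, and $P_y=Q_y=0$ otherwise. These variables have mean zero and take values in $[-3\delta,2]$. For $y\in W$,
\[\E P_y^2\le\E(A(x,y)-A\nu_i(x))^2\le\frac1M\sum_gA\omega_g(y)+\delta^2\le11p,\]
and the same holds for $Q_y$. The resulting kernel $K$ equals $K^*$ on $W\times W$ and vanishes elsewhere, so Lemma~\ref{lem:key} applies with $\nu_i$ and $\nu_j$. Together with \eqref{eq:W}, it shows that the edges on which $K^*\ge C_0$ have $(\nu_i\times\nu_j)$-measure at most $2p^{1.25}$. Writing $AK^*$ for the pointwise product, the Cauchy--Schwarz inequality and \eqref{eq:HS} give
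\begin{align}
\beta\,\E[L_{gi}(x,\cdot),L_{gj}(x,\cdot)]_{ij}=(\nu_i\times\nu_j)(AK^*)&\le C_0\langle\nu_i,A\nu_j\rangle+\sqrt{2p^{2.05}}\notag\\
&\le C_0\langle\nu_i,A\nu_j\rangle+p.\label{eq:L}
\end{align}

It remains to compare $\xi_x^i$ with $-L_{gi}(x,\cdot)$. Both have $\nu_i$-mean zero and, with $\kappa=A\nu_i(x)\le\delta$,
\[\xi_x^i+L_{gi}(x,\cdot)=-\frac{\kappa}{1-\kappa}(A(x,\cdot)-\kappa)-(A\omega_g-\nu_i(A\omega_g)).\]
Since $A\omega_g\le2\delta$ on $W$, \eqref{eq:W} shows that this function has norm at most $2\delta^{3/2}+(4\delta^2+p^{10})^{1/2}\le3\delta$ in $L^2(\nu_i)$. Also, $\|\xi_x^i\|_{\nu_i}\le\sqrt{2\delta}$, so $\xi_x^i$ and $L_{gi}(x,\cdot)$ both have norm at most $2\sqrt\delta$. The same estimates hold for $j$. By \eqref{eq:op},
\[\beta\left|[\xi_x^i,\xi_x^j]_{ij}-[L_{gi}(x,\cdot),L_{gj}(x,\cdot)]_{ij}\right|\le12M\delta^{3/2}\le p.\]
Combined with \eqref{eq:L}, this proves \eqref{eq:goal}.
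\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ind}]
Taking every $\nu_i$ to be uniform shows that $\Phi(V)\le\beta p/2=a/2$. Start with $U=V$ and $I=\emptyset$. Repeatedly add the vertex $x$ given by Lemma~\ref{lem:step} to $I$ and delete its neighbours from $U$. We can do this $\lfloor a/(4C_0p)\rfloor$ times while keeping $\Phi(U)\le a$, and this number is at least $ch/p$ if $c$ is small enough. The resulting set $I$ is independent and has no neighbours in $U$. Since $\Phi(U)\ge\log(N/|U|)$, we have $|U\setminus I|\ge e^{-a}N-a/p\ge e^{-h}N$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Recall that $q=s/k$ and $\Lambda=\log(1/q)\ge1$.

We begin with the lower bound. Let $p=q\Lambda\le1/e$ and $N=\lfloor np^{-s}/6\rfloor$, and colour each edge of $K_N$ red independently with probability $p$. Note that $(1-p)^k\le q^s\le p^s$. The number of common red neighbours of a given $s$-set, or of common blue neighbours of a given $k$-set, is therefore binomial with mean at most $n/6$. It reaches $n$ with probability at most $(e/6)^n\le2^{-n}$. Since $N\le ne^{k/e}$ and $n\ge10k^2$, we have $2N^k2^{-n}<1$, so some colouring contains neither book.

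For the upper bound, let $c$ be the constant of Theorem~\ref{thm:ind}, let $s_0=\max(200,10^5/c)$ and take $C$ sufficiently large in terms of $c$. Fix $n$ and $k$ and use induction on $s$. Suppose that we have a colouring of $K_N$, where
\[N=\lfloor n(C/q)^s/\Lambda^{s-1}\rfloor,\]
with no red $B_n^{(s)}$ and no blue $B_n^{(k)}$. If $s=1$ or $\Lambda\le C/30$, then $N\ge ne^{3s}q^{-s}$, contradicting Lemma~\ref{lem:chase}. We may therefore assume that $s\ge2$ and $\Lambda>C/30$. In particular, $\Lambda$ is as large as we like. Set $p=30q\Lambda/C$ and note that
\[q\le p\le q\Lambda,\qquad\Lambda/2\le\log(1/p)\le\Lambda,\qquad N\ge n(q\Lambda)^{-s}.\]
A red neighbourhood contains no red $B_n^{(s-1)}$. By induction, every red degree is less than
\[n\left(\frac{Ck}{s-1}\right)^{s-1}\Lambda^{-(s-2)}\le en(C/q)^{s-1}\Lambda^{-(s-2)}\le pN.\]

Suppose first that $s\ge s_0$, and let $h=10^{-5}s\Lambda\ge c^{-1}\log(1/p)$. As $\log\Lambda\le10^{-5}\Lambda$, we have $e^{-h}N\ge nq^{-0.9999s}$. By Lemma~\ref{lem:drc}, the red graph is $(h,q^{0.95})$-sparse and, hence, $(h,p^{0.95})$-sparse. Theorem~\ref{thm:ind} then gives a blue clique of order at least
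\[\frac{ch}{p}=\frac{10^{-5}cC}{30}\,k\ge k\]
with at least $e^{-h}N\ge n$ common blue neighbours. This contains a blue $B_n^{(k)}$, a contradiction.

Suppose now that $2\le s<s_0$. Here we follow~\cite{AKS}, using their theorem that a triangle-free graph with $m$ vertices and average degree at most $d$, where $d\ge3$, has an independent set of order at least $c_1m(\log d)/d$, for an absolute constant $c_1>0$. By Lemma~\ref{lem:chase}, the number of red triangles on any red edge is less than
\[ne^{3s}q^{-(s-2)}\le e^{3s}q^2\Lambda^sN\le p^{3/2}N.\]
Choose a random set of $m=\lceil p^{-1.1}\rceil\le N$ vertices. In expectation, it spans at most $pm^2$ red edges and at most $p^{2.5}m^3\le4p^{0.3}m$ red triangles. With probability at least $1/2$, it therefore spans at most $4pm^2$ red edges and at most $m/2$ red triangles. In that case, deleting a vertex from each triangle leaves a triangle-free red graph with at least $m/2$ vertices and average degree at most $16pm$. The set then contains a blue clique of order at least
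\[\frac{c_1\log(1/p)}{320p}\ge\frac{c_1C}{19200s_0}\,k\ge2k.\]
Let $\iota$ be the probability that a random set of $2k$ vertices spans a blue clique. Since $m\le2k^{1.1}$, we have shown that
\[\iota\ge\frac12\binom{m}{2k}^{-1}\ge\frac12\left(\frac{2k}{em}\right)^{2k}\ge\left(\frac{k^{-0.2}}{2e^2}\right)^k.\]
On the other hand, expose the $2k$ vertices one at a time. For them to span a blue clique, the last $k$ must all be common blue neighbours of a blue $K_k$ formed by the first $k$, and there are fewer than $n$ such neighbours. As $N\ge n(q\Lambda)^{-2}\ge4kn$,
\[\iota\le\left(\frac{n}{N-2k}\right)^k\le k^{-k}.\]
Since $k\ge e^\Lambda$ is large, the two estimates are incompatible. This completes the proof.

\section{Concluding remarks}

The constant $C$ produced by our argument is very large, so Theorem~\ref{thm:main} improves on \eqref{eq:ES} only when $k/s$ is large and gives nothing new for diagonal Ramsey numbers. The natural off-diagonal reading of Thomason's conjecture would have $C=1+o(1)$ as $s$ and $k/s$ tend to infinity. Our proof loses a constant factor in two ways: it uses only a small part of the available entropy, and the induction allows red neighbourhoods to be sparser than the graph itself. The second effect does occur in the geometric colourings of Ma, Shen and Xie~\cite{MSX}, so it would be interesting to know whether such colourings beat the random one for books by a factor exponential in $s$.

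Our lower bound needs polynomially many pages, and we do not know whether Corollary~\ref{cor:cliques} is tight up to the value of $C$. A random colouring gives only about the square root of that bound, so a matching construction would presumably have to build on the algebraic one of Brada\v{c}~\cite{B}.

Finally, the proof of Theorem~\ref{thm:ind} relies on each step of the greedy algorithm deleting only a small proportion of the vertices. When there are many colours and all the forbidden cliques have the same order, every step deletes almost all of them. Whether a logarithmic saving at each step is possible in that setting remains a natural question.

\begin{thebibliography}{99}

\bibitem{AKS} M. Ajtai, J. Koml\'os and E. Szemer\'edi, A note on Ramsey numbers, \emph{J. Combin. Theory Ser. A} \textbf{29} (1980), 354--360.

\bibitem{BHT} I. Balla, L. Hambardzumyan and I. Tomon, Factorization norms and an inverse theorem for MaxCut, arXiv:2506.23989.

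\bibitem{B} D. Brada\v{c}, Off-diagonal Ramsey numbers, arXiv:2605.28793.

\bibitem{CGMS} M. Campos, S. Griffiths, R. Morris and J. Sahasrabudhe, An exponential improvement for diagonal Ramsey, \emph{Ann. of Math.} \textbf{203} (2026), 869--932.

\bibitem{C} D. Conlon, The Ramsey number of books, \emph{Adv. Comb.} (2019), Paper No. 3.

\bibitem{CFW1} D. Conlon, J. Fox and Y. Wigderson, Ramsey numbers of books and quasirandomness, \emph{Combinatorica} \textbf{42} (2022), 309--363.

\bibitem{CFW2} D. Conlon, J. Fox and Y. Wigderson, Off-diagonal book Ramsey numbers, \emph{Combin. Probab. Comput.} \textbf{32} (2023), 516--545.

\bibitem{E} R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, \emph{Geom. Funct. Anal.} \textbf{23} (2013), 532--569.

\bibitem{EFRS} P. Erd\H{o}s, R. J. Faudree, C. C. Rousseau and R. H. Schelp, The size Ramsey number, \emph{Period. Math. Hungar.} \textbf{9} (1978), 145--161.

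\bibitem{ES} P. Erd\H{o}s and G. Szekeres, A combinatorial problem in geometry, \emph{Compos. Math.} \textbf{2} (1935), 463--470.

\bibitem{FS} J. Fox and B. Sudakov, Dependent random choice, \emph{Random Structures Algorithms} \textbf{38} (2011), 68--99.

\bibitem{GNNW} P. Gupta, N. Ndiaye, S. Norin and L. Wei, Optimizing the CGMS upper bound on Ramsey numbers, arXiv:2407.19026.

\bibitem{KM} Z. Kelley and R. Meka, Strong bounds for 3-progressions, in \emph{Proceedings of the 64th IEEE Symposium on Foundations of Computer Science}, 2023, 933--973.

\bibitem{LRZ} Y. Li, C. C. Rousseau and W. Zang, Asymptotic upper bounds for Ramsey functions, \emph{Graphs Combin.} \textbf{17} (2001), 123--128.

\bibitem{MSX} J. Ma, W. Shen and S. Xie, An exponential improvement for Ramsey lower bounds, arXiv:2507.12926.

\bibitem{M} R. Morris, Some recent results in Ramsey theory, arXiv:2601.05221.

\bibitem{O} OpenAI, \emph{The sharp logarithmic exponent of $r(5,t)$} and \emph{Sharp logarithmic exponents for fixed off-diagonal Ramsey numbers}, preprints, 2026, available at github.com/openai/math.

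\bibitem{SJ} A. Sinclair and M. Jerrum, Approximate counting, uniform generation and rapidly mixing Markov chains, \emph{Inform. and Comput.} \textbf{82} (1989), 93--133.

\bibitem{ST} B. Sudakov and I. Tomon, Matrix discrepancy and the log-rank conjecture, arXiv:2311.18524.

\bibitem{T} A. Thomason, On finite Ramsey numbers, \emph{European J. Combin.} \textbf{3} (1982), 263--273.

\end{thebibliography}

\end{document}
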